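# Compactly supported scaling functions without compactly supported wavelets: unitary extension with an odd number of channels

Claude

*Autonomous unpublished manuscript*

## Abstract

Multivariate orthonormal wavelets are usually built in two steps. One designs a low-pass filter, which is a unit vector of trigonometric polynomials, and then extends it to a unitary polynomial matrix. Whether the second step is always possible is a long-standing question. We show that it can fail for every odd number $m\ge3$ of channels, and that it can fail at the first high-pass filter: in $7(m-1)/2$ variables there is a polynomial unit vector of length $m$ that is orthogonal to no polynomial unit vector. For even $m$ an orthogonal unit vector always exists. The obstruction is an Euler class with values in Witt groups, and the construction uses an approximation theorem for paraunitary matrices. As an application, we obtain compactly supported orthonormal scaling functions whose wavelet space contains no compactly supported function with orthonormal translates. The smallest example is on $\mathbb R^7$ and has a dilation of determinant three.

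## 1 Introduction

Orthonormal filter banks with finite impulse response are widely used in signal processing, statistics and numerical analysis. A bank with $m$ channels on $\mathbb Z^n$ is described by an $m\times m$ matrix of Laurent polynomials that is unitary on the torus, called a *paraunitary* matrix. Its first column is the low-pass filter, which determines the scaling function. The other columns determine the wavelets. For background see Daubechies (1992) and Vaidyanathan (1993).

The *unitary extension problem* asks whether every polynomial unit vector is a column of a paraunitary matrix. Its counterpart for wavelets asks whether every compactly supported orthonormal scaling function has compactly supported orthonormal wavelets. The answer is positive for two channels, and in one variable (Vaidyanathan, 1993; Lawton et al., 1996).

In several variables, general results require that something be given up. Wavelets exist if compact support is dropped (Gröchenig, 1987; Jia and Shen, 1994). An invertible polynomial extension exists if orthogonality is dropped, by the Laurent version of the Quillen–Suslin theorem (Swan, 1978). A unitary extension exists if a zero entry is appended, which gives a tight frame rather than a basis (Skopina, 2007). The problem itself is a unitary analogue of Serre's problem (Park, 1995), and Skopina (2007) records it as open. A related question concerns compactly supported Wannier functions (Sathe et al., 2021).

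We answer both questions negatively. Theorem 2 shows that a second orthonormal filter exists in all dimensions if and only if $m$ is even. In particular, no number of channels is so large that extension is guaranteed from that number onwards.

Section 3 introduces our obstruction, which adapts the Euler class of Barge and Morel (2000) to Hermitian modules. The role of parity has precedents in the tangent modules of even-dimensional spheres (Swan, 1962) and in the Witt cohomology of Stiefel varieties (Ananyevskiy, 2015). Non-standard definite forms on the affine plane go back to the quaternionic modules of Ojanguren and Sridharan (1971). These examples do not settle the problem on the torus, where the complement of a polynomial unit vector is a free module and has a continuous orthonormal basis.

Section 4 constructs the unit vectors, and Section 5 applies them to wavelets. The longer proofs are given in full in the supplementary material. Coefficients are complex throughout.

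We begin in Section 2 with notation, the main statement and the modules used in the construction.

## 2 Filters and Hermitian Modules

### 2.1 Polynomial unit vectors

Let $A=\mathbb C[z_1^{\pm1},\dots,z_n^{\pm1}]$. Write $a\mapsto a^*$ for the conjugate-linear involution with $z_j^*=z_j^{-1}$, which is complex conjugation on the torus $\mathbb T^n$. For matrices, $*$ includes transposition. We put $|v|^2=v^*v$, and call $v\in A^m$ a *unit vector* if $|v|^2=1$. Its complement is $v^\perp=\{w\in A^m:v^*w=0\}$.

An element $a$ is *real* if $a^*=a$, and $R$ denotes the ring of real elements. An element $\phi$ is *balanced* if $\phi+\phi^*=2$. A vector is *unimodular* if its entries generate the unit ideal. The unitary, special unitary and elementary groups over a ring $B$ are $U_m(B)$, $SU_m(B)$ and $E_m(B)$. We use the following known results; see also Lam (2006).

**Theorem 1 [Suslin (1977); Swan (1978)].** *Let $m\ge 3$.*

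*a. Finitely generated projective $A$-modules are free, and $E_m(A)$ acts transitively on the unimodular vectors of $A^m$.*

*b. If $B$ is a commutative ring, $y\in B^m$ is unimodular and $\nu$ is a row with $\nu y=0$, then $I+y\nu\in E_m(B)$.*

Our main result is the following.

**Theorem 2.**

*a. Let $m=2k+1\ge3$ and $n\ge7k$. There is a unit vector $u\in A^m$ such that $u^\perp$ contains no unit vector. In particular, $u$ is not a column of any paraunitary matrix.*

*b. If $m$ is even, then $u^\perp$ contains a unit vector for every $n$ and every unit vector $u\in A^m$.*

Part b is the familiar choice $(-u_2^*,u_1^*,-u_4^*,u_3^*,\dots)^T$. Part a is proved in Section 4.3.

### 2.2 Modules defined by isotropic lines

Let $X=\operatorname{Spec}A$, and let $\sigma$ be the involution of $X$ induced by $*$. We write $V(\cdot)$ for zero sets in $X$.

**Definition 1.** Let $h\in R$ be squarefree in $A$ and positive on $\mathbb T^n$. An *isotropic line modulo $h$* is a rank one direct summand $\ell\subset(A/h)^2$ on which $v^*v'$ vanishes. Its *slope* is the map $x=v_1/v_2:V(h)\to\mathbb P^1$, which satisfies $x^*=-1/x$. We require that $x$ is not identically $0$ or $\infty$ on any component of $V(h)$. Define
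$$L(\ell)=\{v\in A^2: v \bmod h\in\ell\},\qquad\text{with the form } (v,v')\mapsto v^*v'/h .$$

Locally $L(\ell)$ has a basis $v,hv'$, where $v,v'$ is a basis of $A^2$. Hence it is projective of rank two, and its form is unimodular and positive definite on $\mathbb T^n$.

Suppose that $P^*P=hI_2$, that $\det P$ is a unit multiple of $h$, and that $P$ is non-zero at every point of $V(h)$. Then the image $\ell$ of $P$ modulo $h$ is an isotropic direct summand of rank one, and the columns of $P$ form an orthonormal basis of $L(\ell)$.

## 3 An Obstruction to Unit Vectors

### 3.1 Witt groups and residues

For a field $F\supset\mathbb C$, let $W(F)$ be its Witt ring. We write $\langle a_1,\dots,a_r\rangle$ for a diagonal form and $[S]$ for the class of a symmetric matrix. Put $\langle\!\langle a\rangle\!\rangle=\langle1,a\rangle$ and $\langle\!\langle a_1,\dots,a_r\rangle\!\rangle=\prod_j\langle\!\langle a_j\rangle\!\rangle$. Non-zero constants are squares, so $2=0$ in $W(F)$. The relation
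$$\langle a,b\rangle=\langle a+b,\,ab(a+b)\rangle \tag{1}$$
gives
$$\langle t+i,t-i\rangle=\langle\!\langle 1+t^2\rangle\!\rangle=\langle t\rangle\langle\!\langle 1+t^2\rangle\!\rangle,\qquad \langle1\pm\zeta\rangle\langle\!\langle\zeta\rangle\!\rangle=\langle\!\langle\zeta\rangle\!\rangle. \tag{2}$$

For an open set $U\subset X$, let $(C^\bullet(U),\partial)$ be the Gersten–Witt complex (Balmer and Walter, 2002; Morel, 2012; Fasel, 2020). The group $C^p(U)$ consists of finite sums of terms $(Y,\kappa)_{\pi_1,\dots,\pi_p}$. Here $Y$ is irreducible of codimension $p$, $\kappa\in W(\mathbb C(Y))$, and the $\pi_j$ are local equations at the generic point of $Y$. A change of equations multiplies $\kappa$ by the class of the determinant of the change.

Where $Y$ is regular and the $\pi_j$ generate its ideal, $\partial$ is the sum of the second residues along the divisors of $Y$. For a local equation $\pi$ and a unit $a$, the residue of $\langle a\rangle$ is zero and that of $\langle\pi a\rangle$ is $\langle a\rangle$. The differential commutes with $\sigma$ and with multiplication by $\langle a\rangle$ for units $a$.

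This complex is a flasque resolution of the Zariski Witt sheaf $\mathbf W$ (Balmer et al., 2002). Homotopy invariance and localisation give $H^p(Y\times\mathbb G_m,\mathbf W)=H^p(Y,\mathbf W)\oplus\langle z\rangle H^p(Y,\mathbf W)$ for smooth $Y$. Consequently,
$$H^p(X,\mathbf W)=0\quad(p>0),\qquad W_0:=H^0(X,\mathbf W)=\mathbb F_2[\mathbb Z^n/2\mathbb Z^n]. \tag{3}$$
The ring $W_0$ is spanned by the classes of monomials, and $\sigma$ acts trivially on it. In particular, $\langle\!\langle z_1,\dots,z_r\rangle\!\rangle\ne0$ for $r\le n$.

### 3.2 The class of an isotropic line

**Definition 2.** Let $U\subset X$ be open and $\sigma$-stable. A closed $\sigma$-stable subset of $U$ is *free* if $\sigma$ fixes none of its scheme points. On $C(U)=\bigoplus_pC^p(U)$ put $D=\partial+1+\sigma$, so that $D^2=0$. Write $c\approx c'$ on $U$ if $c+c'$ is the sum of an element of $DC(U)$ and a chain supported on a free set.

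If $Y$ is closed and disjoint from $\sigma Y$, then $Y\cup\sigma Y$ is free. Examples are $V(|\phi|^2)$ for balanced $\phi$, the set where a slope is $0$ or $\infty$, and the set where a real map to $\mathbb P^1$ equals $\pm i$. Finite unions of free sets are free, and removing a free set from $U$ does not affect $\approx$. We use three rules.

* **(R1)** Let $Z=V(f)$ be smooth and irreducible, with $f$ real. If $\kappa\in W(\mathbb C(Z))$ has no residues outside a free set, then $(Z,\kappa+\sigma\kappa)_f\approx0$.
* **(R2)** Multiplication by $\langle a\rangle$ preserves $\approx$ if $a$ is a unit outside a free set and $a^*/a$ is a square.
* **(R3)** If $\phi$ is balanced, $\sigma c=c$ and $\partial c$ is supported on a free set, then $\langle|\phi|^2\rangle c\approx c$.

For (R1), apply $D$ to $(Z,\kappa)_f$. Rule (R2) holds because the multiplication commutes with $D$ outside the free set. For (R3), apply $D$ to $\langle\phi\rangle c$ and note that $\langle\phi,\phi^*\rangle=\langle1,|\phi|^2\rangle$ by (1).

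**Definition 3.** For an isotropic line $\ell$ modulo $h$ with slope $x$, set
$$\theta(\ell)=\sum_Y(Y,\langle x\rangle)_h\in C^1(X),$$
where $Y$ runs over the components of $V(h)$.

**Theorem 3.** *Let $L_1,\dots,L_k$ be Hermitian $A$-modules. Suppose that each $L_j$ is isometric outside a free set to some $L(\ell_j)$, and that $\theta(\ell_j)\approx \varepsilon_j\in W_0$. If the orthogonal sum $L_1\oplus\dots\oplus L_k$ contains a vector of norm one, then $\varepsilon_1\cdots \varepsilon_k=0$.*

The proof is in Supplement A. The class $\theta(\ell_j)$ vanishes on any open set where $L_j$ has a vector of invertible norm. The components of a vector of norm one provide $k$ such open sets, and these cover $X$. The product in the conclusion is what allows us to pass from three channels to any odd number.

## 4 Construction of the Filters

### 4.1 A module in five variables

Define
$$\phi=1+\tfrac14(z_4+z_5-z_4^{-1}-z_5^{-1}),\qquad \mu=\prod_{j=1}^3\frac{\phi^*+\phi z_j}{2},\qquad v_0=\begin{pmatrix}(\phi^*)^3\\ \mu\end{pmatrix},\qquad f=|v_0|^2. \tag{4}$$
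Then $\phi$ is balanced, so $f\ge1$ on $\mathbb T^n$. The vector $v_0$ is unimodular, because $\mu\equiv z_1z_2z_3$ modulo $\phi^*$. Let $\ell_0$ be the line it spans modulo $f$.

**Proposition 1.** *The element $f$ is prime, $Z=V(f)$ is smooth, and $\theta(\ell_0)\approx0$. There is $G\in SU_2(A/f)$, involving only $z_1,\dots,z_5$, such that every isotropic line $\ell$ modulo $f$ satisfies*
$$\theta(G\ell)\approx\theta(\ell)+\langle\!\langle z_1,\dots,z_5\rangle\!\rangle .$$

The proof is an explicit residue calculation, given in Supplement B. It has the following consequence for spectral factorisation.

**Corollary 1.** *In $5k$ variables there is a Hermitian polynomial matrix $H$ of size $2k$, positive definite on the torus and of determinant one, such that $v^*Hv=1$ has no polynomial solution. In particular, $H$ has no square polynomial spectral factor.*

*Proof.* Take the orthogonal sum of $k$ copies of $L(G\ell_0)$ in disjoint sets of variables. It is free by Theorem 1a, and it has no vector of norm one by Theorem 3. Its Gram determinant is a unit that is positive on the torus. It is therefore a constant, which we rescale to one. If $H=P^*P$ with $P$ square, then $P$ is invertible and a column of $P^{-1}$ has norm one. ∎

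### 4.2 Realisation with three channels

For the extension problem, the module must be the complement of a unit vector. We first construct a vector with poles on a free set, and then remove the poles by the next result.

**Proposition 2.** *Let $\psi\in A$ be balanced, let $s\in A$ be non-zero and comaximal with $\psi$, and put $O=A[1/(s\psi^*)]$. For every $Q\in E_3(O[1/\psi])\,GL_3(O)$ there is $V\in U_3(A[1/|\psi|^2])$ such that $VQ\in GL_3(O)$.*

Supplement C proves this by showing that every elementary matrix is congruent to a paraunitary matrix modulo any power of $\psi$. With two further variables we obtain the three-channel example.

**Proposition 3.** *For $n=7$ there are a unit vector $u\in A^3$ and an isotropic line $\hat\ell$ such that $u^\perp$ is isometric to $L(\hat\ell)$ outside a free set, and $\theta(\hat\ell)\approx\langle\!\langle z_1,\dots,z_7\rangle\!\rangle$.*

The construction is in Supplement D.

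### 4.3 Proof of Theorem 2a

For unit vectors $u\in A^m$ and $u'\in A^{m'}$, put
$$u\circ u'=(u_1,\dots,u_{m-1},\,u_mu'_1,\dots,u_mu'_{m'})^T .$$
The map $v\mapsto v\circ u'$ embeds $A^m$ isometrically in $A^{m+m'-1}$, with orthogonal complement isometric to $u'^\perp$. Hence $u\circ u'$ is a unit vector and $(u\circ u')^\perp\cong u^\perp\oplus u'^\perp$.

Combine in this way $k$ copies of the vector from Proposition 3, written in disjoint sets of seven variables. The result has length $2k+1$. The product of the $k$ classes is $\langle\!\langle z_1,\dots,z_{7k}\rangle\!\rangle$, which is non-zero by (3). By Theorem 3, the complement contains no unit vector. ∎

## 5 Application to Orthonormal Wavelets

Let $M$ be an expanding integer $n\times n$ matrix, let $m=|\det M|$, and let $d_1,\dots,d_m$ represent $\mathbb Z^n/M\mathbb Z^n$. A compactly supported orthonormal scaling function generates a multiresolution analysis $(\mathcal V_j)$. Its mask has the form
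$$m_0(\xi)=m^{-1/2}\sum_{j=1}^m e^{-id_j\cdot\xi}\,u_j(e^{-iM^T\xi}),$$
where the *polyphase vector* $u\in A^m$ is a unit vector and $m_0(0)=1$.

Conversely, such a mask defines a compactly supported orthonormal scaling function if and only if *Cohen's condition* holds (Cohen, 1990; Cohen and Daubechies, 1993; Gröchenig, 1994). The condition asks for a compact neighbourhood $\Omega$ of $0$, congruent to $[-\pi,\pi]^n$ modulo $2\pi\mathbb Z^n$, such that $m_0$ has no zero on $\bigcup_{j\ge1}(M^T)^{-j}\Omega$. This union is compact, so the condition persists under uniformly small changes of $m_0$.

### 5.1 Scaling functions without compactly supported wavelets

**Theorem 4.** *Let $m=2k+1\ge3$ and $n\ge7k$. Let $M$ be a dilation with $|\det M|=m$ that has a compactly supported orthonormal scaling function. Then $M$ has such a scaling function for which $\mathcal V_1\ominus\mathcal V_0$ contains no compactly supported function with orthonormal integer translates. Its mask can be chosen arbitrarily close to the given mask in the uniform norm.*

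The hypothesis holds, for example, when $Me_j=e_{j+1}$ for $j<n$ and $Me_n=me_1$. The indicator of the unit cube is then a scaling function.

*Proof.* Let $u'$ be the polyphase vector of the given mask, and let $u$ be the vector from Theorem 2a. By Theorem 1a, both are null-homotopic as maps $\mathbb T^n\to S^{2m-1}$. Homotopy lifting gives a null-homotopic continuous map $V_0:\mathbb T^n\to SU(m)$ with $V_0u=u'$.

Let $\mathcal G$ be the uniform closure of $SU_m(A)$. By the Trotter and commutator product formulae, the continuous maps $\Xi:\mathbb T^n\to\mathfrak{su}(m)$ with $\exp(t\Xi)\in\mathcal G$ for all real $t$ form a closed Lie algebra. It contains $cE_{jl}-c^*E_{lj}$ whenever $j\ne l$ and $c$ is a constant times a monomial, since these have polynomial exponentials. Such elements generate a dense subalgebra. Hence $\mathcal G$ contains all exponentials, and so it contains $V_0$, which is a finite product of exponentials.

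We can therefore choose $V\in SU_m(A)$ with $Vu$ uniformly close to $u'$. After a small constant rotation, $Vu$ and $u'$ agree at $z=(1,\dots,1)$. The mask of $Vu$ then satisfies Cohen's condition and defines a scaling function.

A compactly supported function in $\mathcal V_1$ has finitely many non-zero coefficients in the orthonormal basis of $\mathcal V_1$. If it were orthogonal to $\mathcal V_0$ and had orthonormal translates, its polyphase vector would be a unit vector in $(Vu)^\perp\cong u^\perp$. No such vector exists. ∎

### 5.2 Discussion

For these dilations, the masks that cannot be completed are dense among all orthonormal masks. Thus, no non-empty condition that is stable under uniformly small changes of the mask can guarantee compactly supported orthonormal wavelets. The relaxations listed in Section 1 still apply: the same low-pass filters have invertible polynomial extensions, and they have tight frame extensions with one extra channel. Theorem 2 shows that this extra channel cannot be avoided in general.

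## 6 Conclusion

We have shown that the unitary extension problem has a negative answer for every odd length $m\ge3$, and that a compactly supported orthonormal scaling function need not have even one compactly supported orthonormal wavelet. The obstruction is invisible to continuous or merely invertible extensions, but is detected by residues of quadratic forms.

Several questions are left open here. We do not claim that $7(m-1)/2$ is the least possible number of variables. Our filters have complex coefficients, and we assert no smoothness for the scaling functions. For even $m\ge4$, Theorem 2 supplies a second column but does not decide whether a full extension exists.

---

## SUPPLEMENTARY MATERIAL

### A. Proof of Theorem 3

**Lemma A1.** *Let $U$ be open and $\sigma$-stable. If $L(\ell)$ has a section $w$ over $U$ whose norm $\nu$ is a unit, then $\theta(\ell)\approx0$ on $U$.*

*Proof.* Put $Jv=(-v_2^*,v_1^*)^T$, so that $\det(v,Jv)=|v|^2$. It follows that $J\ell=\ell$, and that $w,Jw$ is a basis of $L(\ell)$ over $U$. Replace $w$ by $w+cJw$ for a generic constant $c$. Then neither $w$ nor $Jw$ vanishes identically on a component of $V(h)$.

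Write $w=(p,q^*)^T$ and $Jw=(-q,p^*)^T$, so that $|p|^2+|q|^2=h\nu$. On each component of $V(h)$, the functions $p,q,p^*,q^*$ are non-zero and $x=-q/p^*$. Since $w$ and $Jw$ generate $\ell$, the set $V(p,q)$ lies in $V(h)\cap\{x=0\}$, and hence in a free set.

Let
$$\omega=\langle h\nu qp^*\rangle+\langle p^*q^*\rangle,$$
and let $\gamma$ be the part of $\partial\langle pq\rangle$ supported on $V(q)$. The remaining part is supported on $V(p)$. Since $\partial^2=0$, the chain $\partial\gamma$ is supported on $V(p,q)$. Also, by (1),
$$\omega+\sigma\omega=\langle pq\rangle\Big(\langle h\nu\rangle\langle|p|^2,|q|^2\rangle+\langle1,|p|^2|q|^2\rangle\Big)=0 .$$

We compute $\partial\omega$ along each prime divisor.

* On a component of $V(h)$, the residue is $\langle\nu x\rangle$, and $\gamma$ and $\sigma\gamma$ have no term.
* On any other divisor where $qq^*$ vanishes, $h\nu\equiv pp^*$ is a unit. The residue is that of $\langle pq\rangle+\langle p^*q^*\rangle$, which is the corresponding term of $\gamma+\sigma\gamma$.
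* On the remaining divisors, either all entries are units or $h\nu\equiv qq^*$. In both cases the residue is zero.

Thus $D(\omega+\gamma)=\langle\nu\rangle\theta(\ell)+\partial\gamma$. Now apply (R2). ∎

**Lemma A2.** *Let $U_1,\dots,U_k$ be $\sigma$-stable open sets covering $X$. If $\varepsilon_j\in W_0$ and $\varepsilon_j\approx0$ on $U_j$ for each $j$, then $\varepsilon_1\cdots\varepsilon_k=0$.*

*Proof.* A $D$-cycle $c$ supported on a free set is a $D$-boundary. Indeed, its component of least codimension is $\sigma$-invariant. Since $\sigma$ fixes none of the points involved, that component equals $b+\sigma b$ for some $b$ supported on the same free set. Adding $Db$ raises the least codimension, and we repeat. As $D\varepsilon_j=0$, it follows that $\varepsilon_j\in DC(U_j)$.

Consider sheaf cohomology $H^*_\sigma(U,\mathbf W)$, equivariant for the group $\{1,\sigma\}$ (Grothendieck, 1957, Chapter V). It is computed by combining the flasque resolution $C^\bullet$ with the periodic resolution of this group. The total complex is $\bigoplus_{p\le N}C^p(U)$ in degree $N$, with differential $D$. By (3), $H^*_\sigma(X,\mathbf W)$ is the polynomial ring $W_0[t]$ with $\deg t=1$. The class $t^N\varepsilon_j$ is represented by $\varepsilon_j\in C^0$, placed in total degree $N$.

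For $N>n$, the class $t^N\varepsilon_j$ therefore vanishes on $U_j$, and it lifts to cohomology with supports in $X\setminus U_j$. The cup product of these lifts has empty support. Hence $t^{kN}\varepsilon_1\cdots\varepsilon_k=0$ in $W_0[t]$. ∎

To prove Theorem 3, let $(w_1,\dots,w_k)$ have norm one, and let $U_j$ be the open set where the norm of $w_j$ is invertible. These norms sum to one, so the $U_j$ cover $X$. Lemma A1 gives $\varepsilon_j\approx0$ on $U_j$ minus a free set, and hence on $U_j$. Lemma A2 completes the proof. ∎

### B. Proof of Proposition 1

#### B.1 The hypersurface

Put $N=|\phi|^2$. Modulo $\phi$ we have $f\equiv(z_1z_2z_3)^{-1}$. As $f$ is real, $Z$ lies in $U_0=X\setminus V(N)$, whose complement is free. On $U_0$ we replace the coordinates $z_1,z_2,z_3$ by $\zeta_j=z_j\phi/\phi^*$. Define
$$t_j=i\,\frac{1-\zeta_j}{1+\zeta_j},\qquad \Pi=\prod_{j=1}^3(1+t_j^2),\qquad F=1+\Pi,\qquad \lambda=\prod_{j=1}^3(1-it_j).$$
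The $t_j$ are real, and
$$1+t_j^2=\frac{4\zeta_j}{(1+\zeta_j)^2},\qquad \lambda=\frac{(\phi^*)^3}{\mu},\qquad f=\frac{N^3F}{\Pi}.$$

Thus $Z$ is the product of the surface $\Pi=-1$ in $t$-space with an open set in the remaining variables. The surface is smooth, since a critical point would have all $t_j=0$. It is irreducible, since $-1-\{(1+t_1^2)(1+t_2^2)\}^{-1}$ is not a square.

On $Z$ we have $\lambda\lambda^*=-1$, and $\lambda$ is the slope of $\ell_0$. The vector $v_0$ has norm one in $L(\ell_0)$, so Lemma A1 gives
$$\theta(\ell_0)=(Z,\langle\lambda\rangle)_f\approx0. \tag{5}$$

#### B.2 The first three variables

Put $\tau=t_1t_2t_3$, $r=1+t_1^2+t_1^2t_2^2$ and $r'=(1+t_3^2)(1+t_2^2+t_1^2t_2^2)$. Expansion gives
$$rr'-(\tau^2-1)=(1+t_1^2t_2^2)F. \tag{6}$$
Hence $w=r/(\tau+1)=(\tau-1)/r'$ defines a real morphism $Z\to\mathbb P^1$. We claim that
$$(Z,\langle\!\langle1+w^2\rangle\!\rangle)_f\approx\langle\!\langle z_1,z_2,z_3\rangle\!\rangle. \tag{7}$$
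By (R3), we may use the equation $F$ in place of $f$, and $\zeta_j$ in place of $z_j$.

The zero set of $w$ is $\Gamma=\{\tau=1,\ r=0\}$. By (6), the determinant of $(F,w)$ with respect to $(\tau-1,r)$ along $\Gamma$ is $t_1^{-2}$, which is a square. Applying $D$ to $(Z,\langle w^{-1}+i\rangle)_F$ and using (2), we get
$$(Z,\langle\!\langle1+w^2\rangle\!\rangle)_F\approx(\Gamma,1)_{\tau-1,\,r}.$$

Let $H$ be the closure of $\{\tau=1\}$ in $U_0$. The chain $(H,\langle\!\langle r\rangle\!\rangle)_{\tau-1}$ is $\sigma$-invariant, so its boundary is $\approx0$. Where all $t_j$ are finite, this boundary is $(\Gamma,1)_{\tau-1,r}$. The rest of $H$ consists of the six divisors $\Lambda_{jk}=\{t_j=\infty,\ t_k=0\}$, with $j\ne k$.

Let $l$ be the third index. Near the generic point of $\Lambda_{jk}$, an equation of $H$ is $(\tau-1)/t_j=t_kt_l-1/t_j$, and $1/t_j$ is a uniformiser on $H$. The function $r$ has even order there. Up to squares, its leading coefficient is
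$$1+t_2^2\ \text{ on }\Lambda_{13},\qquad 1+t_3^2\ \text{ on }\Lambda_{21},\qquad 1+t_1^2\ \text{ on }\Lambda_{32},$$
and it is $1$ on the other three divisors. On the first three, the residue with respect to $(1/t_j,t_k)$ is therefore $\langle t_l\rangle\langle\!\langle1+t_l^2\rangle\!\rangle=\langle\!\langle\zeta_l\rangle\!\rangle$, by (2). On the others it is zero.

Finally, let $P_k=\{\zeta_k=1\}$. By (2),
$$D\langle1-\zeta_k\rangle=(P_k,1)_{1-\zeta_k}+\langle\!\langle\zeta_k\rangle\!\rangle,$$
$$D(P_k,\langle1+\zeta_j\rangle)_{1-\zeta_k}=(\Lambda_{jk},1)_{1/t_j,\,t_k}+\langle\!\langle\zeta_j\rangle\!\rangle(P_k,1)_{1-\zeta_k}.$$
Hence $(\Lambda_{jk},1)\approx\langle\!\langle\zeta_j,\zeta_k\rangle\!\rangle$. Each of the three non-zero residues contributes $\langle\!\langle\zeta_1,\zeta_2,\zeta_3\rangle\!\rangle$. Since three is odd, (7) follows.

#### B.3 The other two variables

Put
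$$b=\tfrac12(1+z_4+z_5-z_4z_5),\qquad \eta=\tfrac1{4i}(z_4-z_4^{-1}-z_5+z_5^{-1}).$$
Then $\eta$ is real, and expansion gives
$$N=|b|^2+\eta^2,\qquad 2(1-z_4z_5)b=(1+z_4z_5)^2-4z_4z_5\phi. \tag{8}$$
Let $\kappa_0=\langle1-z_4z_5\rangle\langle\!\langle\phi\rangle\!\rangle$. It has residues only on $V(\phi)$, because $\phi=1$ when $z_4z_5=1$. We claim that
$$\langle b\rangle\langle\!\langle N\rangle\!\rangle+\kappa_0+\sigma\kappa_0=\langle\!\langle z_4,z_5\rangle\!\rangle. \tag{9}$$

By the first identity in (8), $\langle\!\langle N\rangle\!\rangle$ represents $|b|^2$. So the left side of (9) is $\sigma$-invariant. The same identity shows that it has no residue on a component of $V(b)$ outside $V(N)$.

On a component of $V(\phi)$ we have $\phi^*=2$, and $(1-z_4z_5)b$ is a non-zero square by the second identity. Hence the residues of the first two terms cancel, and the third has none. By invariance there is no residue on $V(\phi^*)$ either. The left side of (9) therefore belongs to $W_0$.

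To identify it, pass to the field $\mathbb C((z_5))((z_4))$, in whose Witt ring the four monomial classes remain independent. There $b$ and $1-z_4z_5$ are squares, while $\phi$ and $\phi^*$ are each $z_4$ times a square. The left side becomes $0+\langle\!\langle z_4\rangle\!\rangle+\langle z_4z_5\rangle\langle\!\langle z_4\rangle\!\rangle=\langle\!\langle z_4,z_5\rangle\!\rangle$, which proves (9).

#### B.4 Two isotropic lines

Let
$$C=\begin{pmatrix}\lambda&i\lambda\\1&-i\end{pmatrix}\in GL_2(A/f).$$
For $v,v'\in(R/f)^2$ we have $(Cv)^*Cv'=-2i\det(v,v')$. Hence $C\,SL_2(R/f)\,C^{-1}\subset SU_2(A/f)$.

A real morphism $y:Z\to\mathbb P^1$ corresponds to a rank one summand of $(R/f)^2$. The matrix $C$ sends it to an isotropic line $\ell(y)$ of slope $\lambda(y+i)/(y-i)$. By (5),
$$\theta(\ell(y))\approx(Z,\langle\lambda\rangle\langle\!\langle1+y^2\rangle\!\rangle)_f. \tag{10}$$
The class $\langle\lambda(w^2+i)\rangle$ has no residues outside a free set. So (2) and (R1) give $\theta(\ell(w^2))\approx0$.

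For the second line, let $B$ be the symmetric matrix over $R/f$ of the quadratic form
$$\lambda b^*(s_1+is_2)^2+2\eta(s_1^2+s_2^2)+\lambda^*b(s_1-is_2)^2 .$$
In the coordinates $s_1\pm is_2$ its determinant is $-N$, by (8). Thus $B$ is invertible and $\langle\lambda\rangle[B]=\langle b\rangle\langle\!\langle N\rangle\!\rangle$. Set
$$S=wB+\begin{pmatrix}0&B_{11}\\B_{11}&B_{12}\end{pmatrix},\qquad y=\frac{\det S}{S_{22}} .$$

Regard the numerator and denominator of $y$ as homogeneous quadratics in $w$. They have no common zero. At $w=\infty$ the numerator is $\det B$, and a finite common zero would give $S_{12}=S_{22}=0$, that is, $B(1,w)^T=0$. Hence $y$ is a real morphism. Also $S_{22}$ is not identically zero: on $\Gamma$ it equals $i(\lambda b^*+b/\lambda)$, where $\lambda$ depends only on the $t_j$ and $b/b^*$ is non-constant.

Consider
$$\kappa=[S+iE_{11}]+[B]\langle w+i\rangle=\langle S_{22},\,y+i\rangle+[B]\langle w+i\rangle .$$
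It has no residues outside the free set $\{y=\pm i\}\cup\{w=\pm i\}$. Where $w$ is finite, both matrices are invertible. At a pole of $w$, both summands have the residue of $\langle w\rangle[B]$. By (2),
$$\kappa+\sigma\kappa=\langle\!\langle1+y^2\rangle\!\rangle+[B]\langle\!\langle1+w^2\rangle\!\rangle .$$
Apply (R1) first to $\langle\lambda\rangle\kappa$ and then to $\kappa_0\langle\!\langle1+w^2\rangle\!\rangle$. With (10), (9) and (7), this yields
$$\theta(\ell(y))\approx\big(Z,\langle b\rangle\langle\!\langle N,1+w^2\rangle\!\rangle\big)_f\approx\big(Z,\langle\!\langle z_4,z_5,1+w^2\rangle\!\rangle\big)_f\approx\langle\!\langle z_1,\dots,z_5\rangle\!\rangle .$$

The summands of $(R/f)^2$ given by $y$ and by $w^2$ are isomorphic, since each is the tensor square of the summand given by $w$. Their complements are their inverses, so these are isomorphic too. After rescaling one complement, we obtain an element of $SL_2(R/f)$ taking one summand to the other. Conjugating by $C$ gives $G\in SU_2(A/f)$ with $G\ell(w^2)=\ell(y)$.

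#### B.5 Independence of the line

It remains to show that $\theta(G\ell)+\theta(\ell)$ does not depend on $\ell$, up to $\approx$. Write
$$G=\begin{pmatrix}p&-q^*\\q&p^*\end{pmatrix}.$$
If $p$ or $q$ is zero, the square class of every slope is unchanged and there is nothing to prove.

Otherwise let $\ell$ have slope $x$, and put $c=px-q^*$ and $d=qx+p^*$. Then $G\ell$ has slope $c/d$, and $d^*=c/x$. Applying (1) to $pd-qc=1$ and to $c+q^*=px$ gives
$$\langle qd,pc\rangle=\langle pq,cd\rangle,\qquad \langle pc,pq^*\rangle=\langle x,q^*cx\rangle .$$
Adding these, we find
$$\langle x\rangle+\langle c/d\rangle=\langle pq,pq^*\rangle+(1+\sigma)\langle qd\rangle .$$

Let $\tilde d$ correspond to a second line. Outside the free set where one of the four slopes is $0$ or $\infty$, both $d$ and $\tilde d$ are units. They are congruent modulo $q$, so $\langle qd,q\tilde d\rangle$ has no residues there. Rule (R1) proves the independence. ∎

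### C. Proof of Proposition 2

We clear denominators by taking commutators with elements of deep congruence subgroups. This device is familiar from the patching arguments of Quillen (1976) and Suslin (1977). The additional work here is to show that the unitary congruence subgroups are non-trivial. We write $[V,V']=VV'V^{-1}V'^{-1}$, so that
$$[V,V']-I=\{(V-I)(V'-I)-(V'-I)(V-I)\}V^{-1}V'^{-1}. \tag{11}$$

**Lemma C1.** *Let $\xi\in(\mathbb C^\times)^n$ and $a\in A$ satisfy $a(\xi)a^*(\xi)\ne0$. For every $K$ there is $V\in SU_2(A)$ with $V\equiv I$ modulo $|a|^{2K}$ and $V_{21}(\xi)\neq0$.*

*Proof.* Call $a$ *admissible* if $a(\xi)a^*(\xi)\ne0$. Call it *good* if, in addition, for every $K$ the values at $\xi$ of the congruence subgroup modulo $|a|^{2K}$ are Zariski dense in $SL_2(\mathbb C)$. These values are normalised by the constant group $SU(2)$, so one non-central value suffices for density. We show that every admissible element is good.

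Units and divisors of good elements are good. Products of good elements are good by (11).

*Step 1. If $a,b$ are admissible and $g=|a|^2+|b|^2$ is good, then $a$ is good.*

Let $\Delta\subset GL_2(A[1/g])$ be generated by the constant diagonal matrices of $SU(2)$ and
$$\begin{pmatrix}b&-a^*\\a&b^*\end{pmatrix}.$$
This matrix has four non-zero entries at $\xi$. Hence $\Delta(\xi)$ is Zariski dense in $PGL_2(\mathbb C)$, and so is each of its derived subgroups.

The derived subgroups $\Delta^{(j)}$ with $j\geq1$ lie in $SU_2(A[1/g])$. Modulo $a$ the group $\Delta$ is triangular, so (11) shows that $\Delta^{(j+2)}$ is trivial modulo $a^{2^j}$. By unitarity it is also trivial modulo $(a^*)^{2^j}$. By unique factorisation, there is therefore $V'\in SU_2(A[1/g])$ that is non-central at $\xi$ and congruent to $I$ modulo $|a|^{2K}$.

Since $g$ is good, we can choose $V\in SU_2(A)$ congruent to $I$ modulo an arbitrarily high power of $g$, with $[V,V'](\xi)$ non-central. By (11), $[V,V']$ is polynomial and congruent to $I$ modulo $|a|^{2K}$.

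*Step 2. Halving the degree.*

We use induction on the number of variables occurring in $a$, and then on its degree $d$ in the last of them, $z$. After multiplying by a monomial, we may assume that the exponents of $z$ lie in $[0,d]$, with $d\ge1$. Put $j=\lfloor d/2\rfloor$ and $l=j+1$. Write $a=a_0+z^la_1$, where $a_0$ and $a_1$ have $z$-exponents in $[0,j]$.

For $c\in\mathbb C$ with $|c|\ne1$, put
$$\gamma=1+cz^l,\qquad \gamma'=\bar c+z^l,\qquad r=a_0-\bar ca_1,\qquad r'=a_1-ca_0 .$$
Then $\gamma r+\gamma'r'=(1-|c|^2)a$. Define
$$b=\gamma r-\gamma'r'=(1+|c|^2)(a_0-z^la_1)+2cz^la_0-2\bar ca_1,$$
$$g=|r|^2+|r'|^2=(1+|c|^2)(|a_0|^2+|a_1|^2)-2ca_0a_1^*-2\bar ca_0^*a_1 .$$
As $a$ is admissible, none of $b(\xi)$, $b^*(\xi)$ and $g(\xi)$ vanishes identically as a polynomial in $c,\bar c$. Choose $c$ so that $b$, $g$ and $1\pm cz^l$ are admissible.

Since $|1+cz^l|^2+|1-cz^l|^2$ is constant, Step 1 shows that $\gamma$ is good.

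The real element $g$ has $z$-exponents in $[-j,j]$, so $g=s+s^*$ for some $s$ with $z$-exponents in $[0,j]$. Adding an imaginary constant to $s$, we can make $s$ and $s-s^*$ admissible. As $j<d$, the element $s$ is good by induction. Now $|g|^2+|s-s^*|^2=4|s|^2$, so $g$ is good by Step 1.

Finally, $|(1-|c|^2)a|^2+|b|^2=2|\gamma|^2g$ is good. Step 1 shows that $a$ is good. ∎

**Lemma C2.** *If $\psi$ is balanced and $K\geq1$, then every matrix in $E_3(A)$ is congruent modulo $\psi^K$ to a matrix in $U_3(A)$.*

*Proof.* Write $e_{jl}(c)=I+cE_{jl}$. Let $\mathfrak a$ be the set of $c\in A$ for which $e_{13}(c)$ has the stated property. It is an additive group containing $\psi^KA$. Conjugation by diagonal unitary matrices shows that it is stable under multiplication by monomials and by constants of modulus one. Hence $\mathfrak a$ is an ideal. It suffices to find, for each $\xi$ with $\psi(\xi)=0$, an element of $\mathfrak a$ that does not vanish at $\xi$.

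Choose $\epsilon\in A$ congruent to $1$ modulo $\psi^K$ and to $0$ modulo $(\psi^*)^K$. For $l=2,3$, put
$$S_l=\tfrac12(\epsilon E_{1l}-\epsilon^*E_{l1}),\qquad T_l=(I+S_l)(I-S_l)^{-1}.$$
The matrix $T_l$ is unitary over $A[1/g]$, where $g=1+|\epsilon|^2/4$. Modulo $\psi^K$ we have $g\equiv1$ and $T_l\equiv e_{1l}(1)$.

Lemma C1 gives $V\in SU_2(A)$ congruent to $I$ modulo $g^4$, with $V_{21}(\xi)\ne0$. By (11), the matrix $[T_2,[V\oplus1,T_3]]$ belongs to $U_3(A)$. Modulo $\psi^K$, the inner commutator is $I+(V_{11}-1)E_{13}+V_{21}E_{23}$ and the outer one is $e_{13}(V_{21})$. Thus $V_{21}\in\mathfrak a$, and so $\mathfrak a=A$. Permuting coordinates gives the other generators. ∎

To prove Proposition 2, give $GL_3(O[1/\psi])$ the $\psi$-adic topology, in which $GL_3(O)$ is an open subgroup. Since $O/\psi^K=A/\psi^K$, Lemma C2 shows that the closure of $U_3(A[1/|\psi|^2])$ contains $e_{jl}(c)$ for all $c\in O$. Conjugation by diagonal matrices of powers of $\psi/\psi^*$ extends this to all $c\in O[1/\psi]$.

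Write $Q=Q_1Q_2$ with $Q_1$ elementary and $Q_2\in GL_3(O)$. Any unitary $V$ sufficiently close to $Q_1^{-1}$ satisfies $VQ\in GL_3(O)$. ∎

### D. Proof of Proposition 3

We keep $f$, $Z$, $v_0$, $\ell_0$ and $G$ from Section 4.1. Put $\ell_1=G\operatorname{diag}(z_7,1)G^{-1}\ell_0$. The diagonal matrix multiplies slopes by $z_7$. Two applications of Proposition 1 therefore give
$$\theta(\ell_1)\approx\langle\!\langle z_1,\dots,z_5,z_7\rangle\!\rangle. \tag{12}$$
We first transfer this class to a hypersurface whose equation is a single squared modulus.

#### D.1 A reducible hypersurface

Let $\chi$ be the first entry of $Gv_0$. This vector is unimodular and isotropic modulo $f$, so $\chi$ and $\chi^*$ are comaximal modulo $f$. The ideals $(f,\chi)$, $(f,\chi^*)$ and $(f^2-1)$ are thus pairwise comaximal. Choose $\epsilon$, involving only $z_1,\dots,z_5$, congruent to $1$ modulo the first ideal and to $0$ modulo the other two. Then $\phi_1=1-\epsilon+\epsilon^*$ is balanced, lies in $(f,\chi)$, and is congruent to $1$ modulo $f^2-1$.

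Complete $v_0$ to a matrix $Y\in SL_2(A)$. The upper left entry of $GY$ is $\chi$, which is a unit in $(A/f)[1/\phi_1]$. So $GY$ is a product of elementary matrices over that ring. It follows that $G$ lifts to some $\tilde G\in SL_2(A[1/\phi_1])$.

Define
$$\alpha=\phi_1^*(f+1)+z_6\phi_1(f-1),\qquad h=|\alpha|^2,\qquad \zeta=z_6\phi_1/\phi_1^* .$$
The two coefficients of $\alpha$ as a polynomial in $z_6$ are comaximal. Hence $\alpha$ is prime, $Z_+=V(\alpha)$ is smooth, and $\phi_1$ and $\phi_1^*$ are units modulo $h$. Moreover,
$$\alpha+z_6\alpha^*=2\phi_1^*(1+\zeta)f,\qquad \alpha-z_6\alpha^*=2\phi_1^*(1-\zeta). \tag{13}$$
So $Z_+$ and $\sigma Z_+$ meet transversally in $\Sigma=Z\cap\{\zeta=1\}$. In particular, $h$ is squarefree and positive on $\mathbb T^7$.

Consider the congruences
$$a\equiv\tilde Ge_1\pmod\alpha,\qquad a\equiv(e_1^T\tilde G^{-1})^*\pmod{\alpha^*}.$$
They agree modulo $(\alpha,\alpha^*)$, because this ideal contains $f$ and $G$ is unitary. Hence they have a solution $a\in A^2$. It satisfies $|a|^2\equiv1$ modulo $\alpha$, and so modulo $h$. Replacing $a$ by $a(3-|a|^2)/2$, we obtain
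$$|a|^2=1-h^2\rho\quad\text{with }\rho\in R,\qquad a=Ge_1\ \text{ on }\Sigma. \tag{14}$$

#### D.2 The line and its class

Let
$$P=\alpha I_2-2(\phi_1^*+z_6\phi_1)\,v_0v_0^* .$$
By (13), $P$ acts as $-z_6\alpha^*$ on $v_0$ and as $\alpha$ on its orthogonal complement. So $P^*P=hI_2$ and $\det P=-z_6h$. The matrix $P$ could vanish only on $\Sigma$. There it is a unit times $v_0v_0^*$, which vanishes nowhere.

Let $\hat\ell_0$ be the image of $P$ modulo $h$. By Section 2.2, the columns of $P$ are an orthonormal basis of $L(\hat\ell_0)$. Set
$$\hat\ell=\{I_2+(z_7-1)aa^*\}\,\hat\ell_0 .$$
The matrix in braces is unitary modulo $h$. By (14), $\hat\ell_0$ and $\hat\ell$ agree on $\Sigma$ with $\ell_0$ and $\ell_1$ respectively. In particular, both satisfy the slope condition in Definition 1.

Let $\hat x$ and $x$ be the slopes of $\hat\ell$ and $\ell_1$. Applying $D$ to $(Z_+,\langle\hat x\alpha^*\rangle)_\alpha$ and using (13) gives
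$$\theta(\hat\ell)\approx(\Sigma,\langle x\rangle)_{\alpha,\,\alpha^*}=\langle|\phi_1|^2\rangle\,(\Sigma,\langle x\rangle)_{f,\,1-\zeta}.$$
Applying $D$ to $(Z,\langle x(1-\zeta)\rangle)_f$ and using (2) gives
$$(\Sigma,\langle x\rangle)_{f,\,1-\zeta}\approx\langle\!\langle\zeta\rangle\!\rangle\,\theta(\ell_1).$$
By (R3) and (12), we conclude that $\theta(\hat\ell)\approx\langle\!\langle z_6\rangle\!\rangle\theta(\ell_1)\approx\langle\!\langle z_1,\dots,z_7\rangle\!\rangle$.

#### D.3 The unit vector

Write $g=|a|^2$, and put $\rho_1=h\rho(1+g/2)$ and $\rho_2=\rho g(3+g)/4$. By (14), $\rho-\rho_1^2=g\rho_2$. Define
$$a_3=\alpha\Big(\frac{g+\rho_2}{2}+i\rho_1\Big),\qquad \psi=1+ih\,\frac{g-\rho_2}{2}.$$
Then $\psi$ is balanced, $\psi\equiv1$ modulo $h$, and
$$g+h|a_3|^2=|\psi|^2 .$$
The vector $y=(a_1,a_2,a_3)^T$ is unimodular over $A$. Indeed, modulo $(a_1,a_2)$ we have $g=0$ and $h^2\rho=1$, so $a_3=i\alpha h\rho$ is a unit.

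Put $A^\circ=A[1/|\psi|^2]$. On three-dimensional space over the fraction field of $A$, use the Hermitian form
$$\beta(v,v')=\frac{v_1^*v_1'+v_2^*v_2'}{h}+v_3^*v_3' .$$
The map
$$\mathcal Uv=v+(z_7-1)\,y\,\frac{\beta(y,v)}{\beta(y,y)}=v+(z_7-1)\,y\,\frac{a_1^*v_1+a_2^*v_2+ha_3^*v_3}{|\psi|^2}$$
is an isometry of $\beta$. Its inverse is obtained by replacing the factor $z_7-1$ with $z_7^{-1}-1$, so both have entries in $A^\circ$. Modulo $h$, the map $\mathcal U$ acts on the first two coordinates as $I_2+(z_7-1)aa^*$. Over $A^\circ$ it therefore takes $L(\hat\ell_0)\oplus A$ onto $L(\hat\ell)\oplus A$.

The first of these modules has the columns of $T=P\oplus1$ as an orthonormal basis. Hence $Q=T^{-1}\mathcal U^{-1}T$ is unitary for the standard form. Its last column $u^\circ=Qe_3$ is a unit vector in $(A^\circ)^3$, and the complement of $u^\circ$ is isometric to $L(\hat\ell)\otimes A^\circ$.

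It remains to remove the poles of $u^\circ$. Let $O=A[1/(h\psi^*)]$. Then $T\in GL_3(O)$, so $\hat y=T^{-1}y$ is unimodular over $O$. We have $Q=I+c\hat y\nu$, where $c=z_7^{-1}-1$ and $\nu$ is a row over $O[1/\psi]$ with $\nu\hat y=1$. Choose a row $\nu_0$ over $O$ with $\nu_0\hat y=1$. Then
$$Q=\{I+c\hat y(\nu-\nu_0)\}\,(I+c\hat y\nu_0).$$
The first factor is elementary by Theorem 1b. The second has determinant $z_7^{-1}$, so it belongs to $GL_3(O)$.

Proposition 2 now gives $V\in U_3(A^\circ)$ with $VQ\in GL_3(O)$. The unit vector $u=Vu^\circ$ has entries in $A^\circ$. Both $u=VQe_3$ and $u^*=e_3^T(VQ)^{-1}$ have entries in $O$, so $u$ has no pole along $V(\psi)$ or $V(\psi^*)$. Thus $u\in A^3$. Outside the free set $V(|\psi|^2)$, its complement is isometric to $L(\hat\ell)$. ∎
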